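\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Claim}[equation]{Claim}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bd}{\mathbf d}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Err}{\operatorname{Err}}\newcommand{\Var}{\operatorname{Var}}

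\begin{document}
\title{Poisson statistics for the long vectors of a random lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in each fixed dimension $n\ge5$ the lengths of the long vectors of a random lattice have Poisson statistics. Equivalently, the Berry--Tabor conjecture holds in probability for flat tori of dimension at least five. It follows that almost every such torus has unbounded normalized spectral gaps.
\end{abstract}

\section{Introduction}
For $X\in\GL_n(\R)$, let $N_X(t)$ count the vectors of the lattice $X\Z^n$ of length at most $t$, and let $\varpi$ be half the volume of the unit ball. Form the numbers $\varpi|x|^n/|\det X|$, one for each pair $\pm x$ of nonzero lattice vectors, and list them as $\xi_1\le\xi_2\le\cdots$. Then $\xi_j\sim j$. This sequence records the jumps of $N_X$. It is also the Laplace spectrum of the dual flat torus, rescaled to unit spacing and with the multiplicity two removed.

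Holmin \cite{Ho} explains the expected size $t^{(n-1)/2}$ of the remainder in $N_X(t)$ by treating the contributions near the sphere as independent. He confirms it in mean square over compact sets of lattices for $n=2,3$, and Kelmer \cite{Ke} does so for all $n$. The strongest form of this independence is the conjecture of Berry and Tabor \cite{BT}: for generic $X$, the sequence $\xi_j$ should look locally like a Poisson process.

In a fixed dimension, only finitely many correlations have been computed. For $n=2$ the pair correlation is Poissonian for almost every lattice, by Sarnak \cite{Sa}, and under a Diophantine condition, by Eskin, Margulis and Mozes \cite{EMM}. Aistleitner, Blomer and Radziwi\l\l{} \cite{ABR} treat the triple correlation on average. Kim, Marklof and Welsh \cite{KMW} treat the pair correlation for three-dimensional boxes. VanderKam \cite{Va} obtains the correlations of order at most $n/2$ for almost every lattice. The full Poisson law is known when the dimension tends to infinity \cite{So,Kl}, and when the ball is replaced by a random body with infinitely many parameters \cite{Si,Ma}.

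Our main result gives the full law in a fixed dimension.

\begin{Theorem}\label{main}
Let $n\ge5$, and let $X$ have an absolutely continuous distribution on $\GL_n(\R)/\GL_n(\Z)$. Fix disjoint bounded intervals $I_1,\dots,I_r$ and integers $k_1,\dots,k_r\ge0$. As $T\to\infty$, the proportion of $\tau\in[0,T]$ for which each $\tau+I_l$ contains exactly $k_l$ of the $\xi_j$ converges in probability to
\[\prod_{l=1}^r e^{-|I_l|}\frac{|I_l|^{k_l}}{k_l!}.\]
Moreover, for every $a\ge0$,
\[\frac1J\#\{j\le J:\xi_{j+1}-\xi_j>a\}\longrightarrow e^{-a}\qquad\text{in probability as }J\to\infty.\]
\end{Theorem}

When the lattice is random, no average over the radius is needed.

\begin{Theorem}\label{shell}
Let $n$ and $X$ be as above, fix $a>0$, and define $t'$ by $\varpi(t'^n-t^n)=a|\det X|$. As $t\to\infty$, the variable $\frac12(N_X(t')-N_X(t))$ converges in distribution to a Poisson variable of mean $a$.
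\end{Theorem}

\begin{Corollary}\label{gaps}
Let $n\ge5$. There is a sequence of values of $J$ along which the gap distribution of almost every $X$ converges to the exponential law. In particular $\limsup_j(\xi_{j+1}-\xi_j)=\infty$ for almost every $X$.
\end{Corollary}

We compute no correlation of order above three. A limit of the local process is a stationary family of hyperplanes in the space of quadratic forms, no two of them parallel. Davidson conjectured that such families are mixtures of Poisson processes, but Kallenberg \cite{Ka} found a counterexample built from a lattice. Our hyperplanes have two further properties: their normals lie on a curved variety, and they inherit a $p$-adic symmetry with a spectral gap. Supposing that the limit is not Poisson, we use the spectral gap to construct a process whose only small self-joinings are shears. Curvature then shows that two typical configurations which agree on one large ball agree on all larger balls, up to an affine map. This is impossible for independent configurations.

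The conditional intensities that we use go back to Papangelou \cite{Pa}, and the choice of an extremal factor follows Ekeland \cite{Ek}. Following two nearby configurations until they begin to separate is Ratner's idea \cite{Ra}. For a related rigidity theorem on random subsets of $\Z^d$, see Fr\k{a}czyk and Machado \cite{FM}.

Sections \ref{sT} through \ref{sdrift} prove Theorem \ref{main}. We deduce Theorem \ref{shell} and Corollary \ref{gaps} in Section \ref{slast}.

\begin{Remark}
The proof gives no rate, and so does not give almost sure convergence along all $T$. The cases $n\le4$ remain open. The essential use of $n\ge5$ is in Lemma \ref{hecke}.
\end{Remark}

\section{Notation}
Fix $n\ge5$ and $p=3$. The positive constants $c,C$ may depend on objects already fixed.

\paragraph{Points.}
Let $\cQ$ be the space of real quadratic forms in $n$ variables. We view them as functions on the unit sphere, so $\cQ$ contains the constants. Put $\Gamma=(\Q_p/\Z_p)^{n-2}$ and $G=\cQ\times\Gamma$. A \textbf{direction} is a pair $v=(\pm\theta,[m])$, where $\theta$ is a unit vector and $m\in\Z_p^{n-2}$ is a primitive vector taken up to units. Put
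\[G_v=\{(q,\gamma)\in G:q(\theta)=0,\ m\cdot\gamma=0\}.\]
A \textbf{flat} of order $e\ge0$ with normal $m$ is a coset of $\{\gamma\in\Gamma:p^em\cdot\gamma=0\}$.

A \textbf{point space} $Z$ has finitely many \textbf{types} $i$, and its points are $z=(s,\theta,A,i)$. Here $s\in\R$, and $\theta$ ranges over a manifold $\Theta_i$ which is the sphere or real projective space. The flat $A$ has order $e_i$, and its normal ranges over one orbit of a fixed principal congruence subgroup $K_p\subset\SL_{n-2}(\Z_p)$. The group $G$ acts by
\[(q,\gamma)z=(s+q(\theta),\theta,A-\gamma,i).\]
With $K=\mathrm{SO}(n)\times K_p$, the group $G\rtimes K$ is transitive on each type. We write $\lambda$ for an invariant measure, $u=(\theta,[m],i)\in U$ for the $G$-orbit of $z$, and $Z_v$ for the set of points with direction $v$. A \textbf{line} is obtained from a point by varying only $s$. Intensities are measured in $\{0\le s<1,\ 0\in A\}$.

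\paragraph{Weight systems.}
A \textbf{system} is a standard probability space with a measure-preserving action of $G$. A \textbf{weight system} is an equivariant random measure $\mu$ on $Z$ with two properties: it gives mass at most one to each value of $\pm\theta$, and its conditional expectation on the $\cQ$-invariant sets is at most $C\lambda$. Conditional expectation onto a factor preserves both properties. Let $\mu_v$ and $\mu_u$ be the restrictions to a direction and to an orbit. Directions with $\mu_v\ne0$ are \textbf{atoms}, and the rest of $\mu$ is its \textbf{diffuse part} $\mu^c$. A \textbf{process} is a weight system consisting of unit point masses.

A \textbf{test function} $\varphi:Z\to[0,1]$ is compactly supported, smooth in $(s,\theta)$ and locally constant in $A$. Fix a countable dense family $\varphi_j$ of them, and put
\[F_\varphi(\mu)=e^{-\mu^c(\varphi)}\prod_v(1-\mu_v(\varphi)).\]
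The \textbf{rounding} of $\mu$ chooses at most one point from each $\mu_v$, independently and with these probabilities, and adds a Poisson process of intensity $\mu^c$. Its law is determined by the numbers $\E F_{\varphi_j}(\mu)$. For two laws put
\[\bd(\mathbf A,\mathbf B)=\sum_jc_j\sup_{g\in G\rtimes K}|\mathbf A(F_{\varphi_j\circ g})-\mathbf B(F_{\varphi_j\circ g})|,\]
where $c_j>0$ decays fast enough to absorb all constants depending on $j$.

\paragraph{Labels, marks and signals.}
A \textbf{label} is a family of random variables $\xi_v$, each invariant under $G_v$, supported on the atoms of countably many weight systems. An example is $\mu_v(\varphi)$. A \textbf{mark} on a process $\Xi$ attaches a number to each point, in such a way that the number travels with the point under $G$. An object is \textbf{visible} if it is a measurable function of $\Xi$.

Let $\bP$ be the law of $\Xi$, and let $\bP^z$ be its reduced Palm law at $z$. The \textbf{signal} $\bE_v$ is the empirical law of the translates of $\Xi\setminus Z_v$ along $G_v$. It exists on the support of any label, by the ergodic theorem. We call $\Xi$ \textbf{Palm ergodic} if every $\bP^z$ is ergodic under $G_v$. In that case $\bE_v=\bP^z$ for all $z\in\Xi$, and every visible mark is a function of $u$.

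\paragraph{Norms and joinings.}
Let $\varrho(z)=e^{-|s|}1_{0\in A}$. For a difference $\Delta$ of weight systems without diffuse part, put
\[\|\Delta\|_1=\E\sum_u|\Delta_u(\varrho)|,\qquad\|\Delta\|^2=\E\sum_u\Delta_u(\varrho)^2.\]
On each orbit a test function is an integrable combination of translates of $\varrho$. So these norms control the same sums formed with any test function.

A \textbf{joining} is a system carrying two copies $\Xi,\Xi'$ of a process. The group $K$ acts on joinings by conjugation. The \textbf{cost} of a joining is $\|\Xi-\Xi'\|_1$. A point $z\in\Xi$ has \textbf{displacement} $\delta_z$ if $\Xi'$ contains the point of the same line with coordinate $s+\delta_z$. If there is no such point, $\delta_z=\infty$. The cost is comparable to the mean of $\min(1,|\delta_z|)$. We write $T_\delta$ for the shear $s\mapsto s+\delta$.

\section{Transversality}\label{sT}
\begin{Lemma}\label{T}
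In an ergodic system the following hold.
\begin{enumerate}
\item[(a)] $G_v$ acts ergodically for almost every $v$.
\item[(b)] Distinct atoms of weight systems have distinct values of $\pm\theta$.
\item[(c)] For $k\le3$ and nonnegative labels $\xi^1,\dots,\xi^k$,
\[\E\sum_{v_1,\dots,v_k\text{ distinct}}\ \prod_j\xi^j_{v_j}=\prod_j\E\sum_v\xi^j_v.\]
\item[(d)] The diffuse part of a weight system is not random.
\end{enumerate}
\end{Lemma}
\begin{proof}
A nontrivial character of $G$ is trivial on $G_v$ only for a null set of $v$. Applying Fubini's theorem to spectral measures gives (a).

If $v'\ne v$ has the same $\pm\theta$, then $G_v$ fixes $Z_v$ pointwise and moves compact subsets of $Z_{v'}$ to infinity. The total mass over $\pm\theta$ is finite, so averaging over $G_v$ gives (b).

For (c) we may assume integrability. Let $\beta^j$ be the conditional expectation of $\sum_v\xi^j_v\delta_v$ on the $\cQ$-invariant sets. It is absolutely continuous, and its density at $v$ is $G_v$-invariant. By (a) it is not random. The translate of $\xi^j_v$ by $q$ depends only on $t=q(\theta)$; call it $\xi^j_v(t)$. By the ergodic theorem,
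\[V^{-1}\sum_v\xi^j_v(t)\,dt\,\delta_{(t/V,v)}\longrightarrow d\tilde t\times\beta^j\qquad(V\to\infty).\]
Evaluations at up to three distinct points $\pm\theta_j$ are linearly independent on $\cQ$. Hence, for $q$ uniform in the ball of radius $V$, the vector $(q(\theta_j)/V)_j$ has a density which is jointly continuous and does not depend on $V$. Let $\chi$ be a continuous cutoff keeping the $\pm\theta_j$ apart. The average of $\sum\chi\prod\xi^j_{v_j}$ over that ball therefore tends to $\int\chi\,d\beta^1\cdots d\beta^k$. Apply the ergodic theorem again and let $\chi\uparrow1$.

The same computation for two copies of $\mu^c(\varphi)$ has no diagonal term. It shows that the variance is zero, which is (d).
\end{proof}

The proof of (c) uses $\Gamma$ only to make $\beta^j$ constant. It also applies to larger spaces of shears, and to longer tuples on which the evaluations remain independent. We record three consequences.

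\emph{Bessel's inequality.} By (c), $\Var\sum\xi_v=\E\sum\xi_v^2$. Let $F_v$ be the average of a function $F$ over $G_v$. Testing $F$ against truncations of the label $F_v-\E F$ gives
\begin{equation}\label{bessel}
\E\sum_{v\in\cD}|F_v-\E F|^2\le\Var F
\end{equation}
for any equivariant set $\cD$ of atoms.

\emph{Lipschitz bounds.} Apply (c) with an arbitrary label in the first place. It shows that the $G_v$-averages of $F_\varphi(\mu\setminus Z_v)$ and $F_\varphi(\mu'\setminus Z_v)$ differ by at most $C_\varphi\|\mu-\mu'\|_1$. In particular, in an ergodic joining,
\begin{equation}\label{lip}
\bd(\bE_v,\bE'_v)\le C\|\Xi-\Xi'\|_1
\end{equation}
for every atom $v$. Likewise $\bP^z(F_\varphi)$ has two bounded derivatives in $s$.

\emph{Weak limits.} Consider a sequence of ergodic systems carrying processes of intensity at most $C\lambda$, possibly with marks in a compact set. By (c), pairs of points at a nonzero angle below $\e$ have intensity $O(\e)$, and counts in a window of length $L$ have variance $O(L)$. Thus in a weak limit distinct directions stay distinct, costs converge, and all ergodic components have the same marked intensities.

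\section{Setup}\label{ssetup}
Let $g$ be Haar random in $\SL_n(\A)/\SL_n(\Q)$. For nonzero $x\in\Q^n$ write $gx=(w_\infty,w_p,w')$, where $w'$ collects the primes other than $p$. Write $w_p=(m',b,y)\in\Q_p^{n-2}\times\Q_p\times\Q_p$. Fix $d_0$, and keep those $x$ for which $y$ and $w'$ are integral, $\gcd(w')\le d_0$, and $m'=p^em$ with $m$ primitive and $0\le e\le d_0$. Given $\tau>0$, attach to $\pm x$ the data
\[s=\varpi|w_\infty|^n-\tau,\qquad A=\{\gamma:m\cdot\gamma+p^{-e}b\in\Z_p\},\qquad\hat u=\pm(\theta,m,y,w'),\ e,\]
where $\theta=w_\infty/|w_\infty|$. These data range over a space $\hat Z$ which is like a point space, but has a compact set of types. The two preceding sections apply to it unchanged. Let $\bQ_\tau$ be the law of the resulting configuration. The vectors with $b\in\Z_p$ form a Haar random unimodular lattice, apart from a proportion which tends to zero as $d_0\to\infty$.

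The law $\bQ_\tau$ is invariant under $\Gamma$, through the maps $b\mapsto b+\gamma\cdot m'$. It is also invariant under the compact group $\hat K$ generated by $\mathrm{SO}(n)$, $\SL_{n-2}(\Z_p)$ and a group $H$ which fixes every flat. Here $H$ consists of $\prod_{\ell\ne p}\SL_n(\Z_\ell)$ and the maps
\[(m',b,y)\mapsto(cm',cb,c^{1-n}y+l(m')),\]
with $c$ a unit and $l$ an integral linear form. The group $G\rtimes\hat K$ has finitely many orbits in $\hat Z$.

For $Y$ symmetric and traceless, $\exp(Y/\tau)$ acts by $s\mapsto s+n\langle Y\theta,\theta\rangle+o(1)$. So every limit $\bQ$ of the laws $\bQ_\tau$ is invariant under the traceless forms. The constants act on the compact set of these limits by the shift in $s$.

\begin{Claim}\label{reduce}
Theorem \ref{main} follows if, for every $d_0$, the point mass at the Poisson law is the only shift-invariant probability measure on the set of limits.
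\end{Claim}
\begin{proof}
Take $\tau$ uniform in $[0,T]$ and $X$ Haar random and unimodular. The hypothesis implies that $\{\xi_j-\tau\}$ converges in law to a Poisson process. Let $F$ be a bounded local function which is almost surely continuous. Its average over a window of $L$ shifts is then close to the Poisson mean in $L^1$, if $L$ and then $T$ are large. Averaging over windows gives the first assertion.

For the second, let $F$ count the points of $[0,1)$ followed by a gap longer than $a$. It is dominated by the number of points in $[0,1)$, which is uniformly integrable because its mean converges to the Poisson mean. Finally, the $\xi_j$ are unchanged by scaling $X$, and convergence in probability passes to absolutely continuous measures.
\end{proof}

We use two standard results. The first is the adelic mean value formula \cite{We}. For $k<n$, linearly independent $k$-tuples of vectors $gx$ have Haar intensity on $(\A^n)^k$. The Palm law at such a tuple $w$ is the invariant probability measure on a translate of $S_k(\A)/S_k(\Q)$, where $S_k=\SL_{n-k}\ltimes\mathbb G_a^{k(n-k)}$. Write $\E^w$ for its mean.

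The second is uniform decay \cite{Oh}. Let $d\ge3$. In unitary representations of $\SL_d(\Q_p)$ without invariant vectors, the matrix coefficients of unit vectors fixed by a given compact open subgroup tend to zero, uniformly in the representation and the vectors.

\begin{Lemma}\label{hecke}
Let $w$ be a single vector, or a pair whose components $m'$ are independent. Choose a nonzero $\gamma_0\in\Q_p^{n-2}$ orthogonal to these components. Let $A_j$ average over the maps $b\mapsto b+t\gamma_0\cdot m'$ with $t\in p^{-j}\Z_p$. Then
\[\E^w|A_jF-\E^wF|^2\to0\qquad(j\to\infty).\]
This is uniform over all $|F|\le1$ invariant under a fixed compact open subgroup of $\SL_n(\Q_p)$, and over all $w$ whose $p$-adic part lies in a compact set of admissible tuples.
\end{Lemma}
\begin{proof}
The vector $\gamma_0$ exists because $n-2\ge3$. The maps form a root group in a Levi factor $\SL_{n-k}(\Q_p)$ of the stabilizer of $w$, and $n-k\ge3$. A function on $S_k(\A)/S_k(\Q)$ fixed by this factor is fixed by $S_k(\Q_p)$, by Mautner's lemma. It is therefore constant, by strong approximation. Now apply uniform decay.
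\end{proof}

\emph{From now on we suppose that the hypothesis of Claim \ref{reduce} fails, and seek a contradiction.}

\begin{Proposition}\label{start}
There is an ergodic, $\hat K$-invariant, Palm ergodic process $\hat\Pi$ on a nonempty union of orbits in $\hat Z$, with $\bP^z\ne\bP$ for every $z$. If $\delta$ is a bounded mark on an ergodic extension, and $\bar\delta(\hat u)$ is its mean given $\hat u$, then
\begin{equation}\label{uncorr}
\E[\delta_z\delta_{z'}\mid\hat\Pi]=\bar\delta(\hat u)\bar\delta(\hat u')\qquad(z\ne z').
\end{equation}
\end{Proposition}
\begin{proof}
Choose $\bQ$ from an ergodic shift-invariant measure other than the Poisson point mass, and choose $\hat\Pi$ with law $\bQ$. Then $\hat\Pi$ is $G$-invariant. It is not Poisson, since the Poisson law is ergodic under the traceless forms.

Proportional vectors, other than $\pm x$, cannot both lie in a fixed window once $\tau$ is large. So the mean value formula bounds the pair intensity by $\lambda\times\lambda$, and $\hat\Pi$ is a process in our sense.

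For a test function $\varphi$, the function $w\mapsto\E^wF_\varphi$ is equicontinuous in the coordinates of $z$, because a small symmetry moves $z$ to any nearby point. Lemma \ref{hecke} therefore passes to the limit. It shows that, given $\bQ$, the Palm law at $z$ is ergodic under $G_v\cap\Gamma$. The group $G_v$ contains forms of every trace, so it acts ergodically on $\bQ$. This proves Palm ergodicity. Ergodicity follows, since all ergodic components have the same intensity.

For \eqref{uncorr}, Palm ergodicity lets us assume $\bar\delta=0$. In this argument we retain all digits of $b$. Call a bounded function of $(z,z',\hat\Pi)$ a pair function if it is invariant under the joint $p$-adic stabilizer of $z$ and $z'$. We claim that, given $\bQ$ and three points, pair functions attached to the three pairs are uncorrelated: the mean of their product is the product of their means given two points.

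Approximate each pair function by $A_jF$, with $F$ continuous and local. Before the limit in $\tau$, Lemma \ref{hecke} replaces it by a deterministic function $k_\tau(w_1,w_2)$. The product of the three functions $k_\tau$ is integrated against Haar measure. The errors are uniformly integrable, because the moments of independent triples converge to the value given by Lemma \ref{T}(c). Each $k_\tau$ is equicontinuous, in the mean, in all variables except the angle between $\theta_1$ and $\theta_2$. To see this, use rotations, small finite adeles, and elements $\exp(Y/\tau)$ having $\theta_1,\theta_2$ as eigenvectors. The three angles of a triple have a joint density. So each $k_\tau$ may be replaced by its weak limit, which proves the claim.

Apply this to $C(z,z')=\E[\delta_z\delta_{z'}\mid\hat\Pi]$. Its mean given $\bQ,z,z'$ is invariant under the joint stabilizer. Hence it does not depend on $\bQ$ or on the extra digits of $b$, and by Lemma \ref{T}(c) it is zero. So $C(z_1,z_2)C(z_2,z_3)C(z_3,z_1)$ has mean zero.

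Take $M$ copies $\delta^1,\dots,\delta^M$ which are independent given $\hat\Pi$. On each ergodic component, let $R_{ab}$ be the mean of $\delta^a_z\delta^b_z$ over the points. By Lemma \ref{T}(c), the means of $C^2$ and of the cyclic product are $\E R_{12}^2$ and $\E R_{12}R_{23}R_{31}$, up to positive factors. The matrix $R/M$ is positive semidefinite with bounded trace, so
\[(\operatorname{tr}(R/M)^2)^2\le C\operatorname{tr}(R/M)^3.\]
Letting $M\to\infty$ gives $\E R_{12}^2=0$, which is \eqref{uncorr}.

Finally, by Mecke's theorem \cite[Theorem 4.1]{LP}, the orbits on which $\bP^z=\bP$ carry a Poisson process independent of the rest. We discard them. Some orbit remains, and the stated properties are inherited.
\end{proof}

\paragraph{Neglecting deep congruence conditions.}
Put $h_\varphi(z)=\bP^z(F_\varphi)$. By \eqref{bessel}, $h_\varphi-\E F_\varphi$ is square integrable, so it depends on $s$ unless it vanishes. We may therefore choose finitely many pairs of test functions $(\varphi,\chi)$ such that
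\[\mathcal A(\delta)=\sum_{(\varphi,\chi)}\E\sum_z\delta_z^2\,\chi(z)(\partial_sh_\varphi(z))^2\]
is at least $c$ times the mean square of $\delta$. Put
\[\mathcal B(\delta)=\sum_{(\varphi,\chi)}\E\sum_{z\ne z'}\delta_z\delta_{z'}\,\chi(z)\,\partial_sh_\varphi(z)\,\partial_s\varphi(z')\,F_\varphi(\hat\Pi\setminus\{z,z'\}).\]
By \eqref{uncorr}, $\mathcal B$ is a quadratic form in $\bar\delta$ with a bounded kernel.

The quotient of our space by a principal congruence subgroup of $H$ is a point space. Let $\Pi$ be the image of $\hat\Pi$ in it. This process is Palm ergodic and $K$-invariant. As the level grows, the orbits $u$ of the quotient generate the $\sigma$-algebra of $\hat u$. So we may fix the level so high that the chosen test functions descend to the quotient, and
\begin{equation}\label{level}
|\mathcal B(\delta)|\le\tfrac12\mathcal A(\delta)
\end{equation}
for every bounded mark on $\Pi$ which has mean zero given $u$.

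\section{Thickening the process}\label{sthick}
Consider $\mu=\E[\Pi\mid\cF]$, where $\cF$ is a factor invariant under $K$. Suppose that the rounding of $\mu$ has law within $\bd$-distance $\e_0$ of that of $\Pi$.

\begin{Lemma}\label{structure}
If $\e_0$ is small, then $\mu=\sum_{\bar z\in\Xi}\nu_{\bar z}$. Here $\Xi$ is a $K$-invariant, Palm ergodic process on a point space, none of whose Palm laws is its stationary law. Each $\nu_{\bar z}$ is a finitely supported measure which determines, and is determined by, $\bar z$.
\end{Lemma}
\begin{proof}
The diffuse part of $\mu$ is not random. By Palm ergodicity, each type is wholly diffuse or has no diffuse part. A diffuse type would have the stationary law as its Palm law in the rounding, and small $\e_0$ excludes this.

By Palm ergodicity again, $\mu_v=\nu_z$ for $z\in\Pi$, where $\nu_z$ is a nonrandom equivariant function of $z$. The measures $\Pi$ and $\mu$ have the same Campbell measure on $\cF$. Hence $\nu_{z'}=\nu_z$ for $\nu_z$-almost every $z'$. The stabilizer of a nonzero finite measure on $\R\times\Q_p/\Z_p$ is finite, so $\nu_z$ has finite support.

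Thus the set of all $\nu_z$ is obtained from $Z$ by merging types, raising the orders of flats, and possibly identifying $\theta$ with $-\theta$. The last identification involves no translation, since $p$ is odd. So this set is a point space. The Palm laws of $\Xi$ are images of those of $\Pi$, and are therefore ergodic. They differ from the stationary law for the same reason as above.
\end{proof}

\begin{Lemma}\label{meanzero}
If $\e_0$ and $t_0$ are small, then the following holds. Let $\Xi'=T_\delta\Xi$ be an ergodic joining with $\|\delta\|_\infty\le t_0$. If $\delta$ has mean zero given $u$, then $\delta=0$.
\end{Lemma}
\begin{proof}
Otherwise take counterexamples with $\e_0,t_0\to0$. Let $h^*_\varphi$ be the Palm functions of the rounding of $\mu$. They converge to $h_\varphi$ together with their first derivatives. Since $\Xi$ and $\Xi'$ are Palm ergodic with the same law, the $G_v$-average of
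\[F_\varphi(T_\delta\mu\setminus Z_v)-F_\varphi(\mu\setminus Z_v)\]
equals $h^*_\varphi(z+\delta_z)-h^*_\varphi(z)$, at every point $z$ of the rounding and after every translation. The Lipschitz bound then gives $\|\delta\|_\infty\le C\|\delta\|_2$.

Multiply the identity by $\delta_z\chi(z)\partial_sh_\varphi(z)$, sum over $z$, and divide by $\|\delta\|_\infty^2$. The Taylor remainder tends to zero by Lemma \ref{T}(c). In a weak limit we obtain a nonzero bounded mark on $\Pi$, of mean zero given $u$, for which $\mathcal A=-\mathcal B$. This contradicts \eqref{level}.
\end{proof}

Fix such an $\e_0$. Call a passage from $\cF$ to a smaller $K$-invariant factor $\cF'$ \textbf{allowed} if the roundings of $\mu$ and $\mu'=\E[\Pi\mid\cF']$ have laws within distance
\[\e_1(\|\mu\|^2-\|\mu'\|^2),\qquad\text{where }\e_1=\e_0/\|\Pi\|^2.\]
Here the norm ignores diffuse parts. By Lemma \ref{T} it is a sum of variances, so $\|\mu\|^2-\|\mu'\|^2=\|\mu-\mu'\|^2$.

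Allowed passages compose. Start from the whole system, and at step $j$ make an allowed passage which comes within $1/j$ of the least possible value of $\|\mu'\|^2$. The reverse martingale theorem shows that passage to the intersection of these factors is allowed. \emph{We fix this intersection. No allowed passage changes its $\mu$.} From now on $Z,U,\lambda,\bP$ refer to the corresponding process $\Xi$.

\begin{Lemma}\label{terminal}
There is $\sigma_0>0$ with the following property. Let $J$ be a symmetric joining, viewed as a Markov operator. If every composition of $K$-conjugates of $J$ has cost at most $\sigma_0$, then $\Xi'=\Xi$ in $J$.
\end{Lemma}
\begin{proof}
The functions fixed by all the conjugates form a $K$-invariant factor $\cF'$. By the mean ergodic theorem, the projection onto it is a limit of convex combinations of compositions. So $\E[\Xi\mid\cF']$ is within $\sigma_0$ of $\Xi$.

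Describe this conditional expectation as in Lemma \ref{structure}. Its measure $\nu_z$ has mass above $1/2$ near $z$, and any two points of its support in one orbit have the same $s$. Therefore $\nu_z=w_i\delta_z$ for constants $w_i$. Put $k=\max(1-w_i)\le C\sigma_0$. Then $\|\mu-\mu'\|_1\le Ck$ and $\|\mu-\mu'\|^2\ge ck$.

Expand $F_\varphi(\mu)$ around $\mu'$. The linear term has mean zero, and the remainder is $O(k^2)$ by Lemma \ref{T}(c). For small $\sigma_0$ the passage to $\cF'$ is thus allowed, and so $k=0$.
\end{proof}

Call $z\in Z_v$ a \textbf{ghost} if $\bE_v=\bP^z$.

\begin{Lemma}\label{ghost}
On any extension, a process consisting of ghosts is contained in $\Xi$. The map $z\mapsto\bP^z$ is injective on each $Z_v$.
\end{Lemma}
\begin{proof}
Let $W$ be a set of values of $\pm\theta$ of small measure. Let $\eta^W$ be the conditional expectation of $\Xi$ over $W$, given $\Xi$ outside $W$. Deleting $W$ changes laws only slightly, so $\bP^z$ and $\bP$ still differ outside $W$. As in Lemma \ref{structure}, $\eta^W$ has no diffuse part.

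For a process of ghosts, the Campbell measure of the pair $(z,\Xi\setminus Z_v)$ is absolutely continuous with respect to that for $\Xi$. So its directions over $W$ are atoms of $\eta^W$. Let $\cD$ consist of the atoms of the $\eta^W$ whose signal is a Palm law $\bP^z$, $z\in Z_v$. By the preceding observation, any finite cover by small sets $W$ gives the same $\cD$, and $\cD$ contains the directions of $\Xi$.

Let $\cF'$ be the $K$-invariant factor generated by $\{(v,\bE_v):v\in\cD\}$. This set is a function of $(v,\Xi\setminus Z_v)$, for any $v\in\cD$. Indeed, we may use a cover in which every $W$ contains the angle of $v$, and deleting one point changes no signal.

Under the Campbell measure of $\cD$, let $\nu_v$ be the conditional expectation of $\Xi_v$ given $(v,\Xi\setminus Z_v)$. It is $G_v$-invariant. Given $(v,\bE_v)$, the configuration $\Xi\setminus Z_v$ has the ergodic law $\bE_v$. So $\nu_v$ is a function of $(v,\bE_v)$. It follows that the $\Xi_v$ are independent given $\cF'$.

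The passage to $\cF'$ therefore does not change the law of the rounding of $\mu$, and is allowed. Hence $\Xi_v=\nu_v$ is a function of $(v,\bE_v)$. This function equals $\delta_z$ when $\bE_v=\bP^z$, which proves both statements.
\end{proof}

\begin{Corollary}\label{near}
\begin{enumerate}
\item[(a)] We have $\bd(\bP^z,\bP)\ge c$. For $z,z'\in Z_v$ we have $\bd(\bP^z,\bP^{z'})\ge c\min(1,|z-z'|)$, where points on different lines are infinitely far apart.
\item[(b)] Let $\cD$ be an equivariant set of atoms, invariant under a dense subgroup of $K$ and disjoint from the directions of $\Xi$. Suppose that each $v\in\cD$ has a point $z$ with $\bd(\bE_v,\bP^z)\le\alpha$, and select the leftmost minimizing $z$. Then the intensity of the selected points is at most a number $\kappa(\alpha)$ which tends to zero with $\alpha$.
\item[(c)] If $f_j$ are weight systems of intensity $\lambda$ on ergodic systems, and their roundings converge in law to $\Xi$, then $\|f_j\|\to\|\Xi\|$.
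\end{enumerate}
\end{Corollary}
\begin{proof}
For (a), the functions $\bP^z(F_{\varphi_j})-\E F_{\varphi_j}$ on $Z_v$ are square integrable and have bounded second derivatives. So they tend to zero at infinity, and they are not all zero. This gives the bound for very near and very distant points. In between, use injectivity and compactness.

If (b) fails, thin the selected points independently to a fixed positive intensity and let $\alpha\to0$. A weak limit is a process of ghosts disjoint from $\Xi$.

For (c), take two roundings which are independent given $f_j$. Seen from a point $z$ of the second, the first, with $Z_v$ deleted, has its own reduced Palm law at $z$. In a weak limit the second thus consists of ghosts of the first, so the two coincide. Their covariances are the variances which make up $\|f_j\|^2$.
\end{proof}

By (a) and \eqref{lip}, in an ergodic joining of small cost, two points with the same direction lie on the same line. Their distance is at most $C$ times the cost.

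\section{Small joinings}\label{ssmall}
\begin{Proposition}\label{rigid}
There are $\sigma>0$ and a finite-dimensional $K$-invariant space $\cV\supseteq\cQ$ of functions on $U$, whose shears preserve $\bP$, such that every ergodic joining of cost at most $\sigma$ has the form $\Xi'=T_\psi\Xi$ with $\psi\in\cV$.
\end{Proposition}

The difficulty is to exclude points with infinite displacement. We first replace the cost by a distance with a doubling property.

Let $\mathcal W$ be the convex set of visible, $K$-equivariant weight systems $f$ without diffuse part, having intensity at most $\lambda$ and mass at least $1/2$ on the line of each point of $\Xi$. Add a diffuse part to $f$ to bring its intensity up to $\lambda$, and let $\Phi_j(f)$ be the resulting mean of $F_{\varphi_j}$. For small $\e>0$ put
\[\mathcal J(f)=-\sum_{j\le1/\e}2^{-j}(\Phi_j(f)-\Phi_j(\Xi))^2-\e\|f\|^2-\e\|f\|_1.\]
Choose $f\in\mathcal W$ within $\eta\le\e$ of the supremum.

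Comparison with $\Xi$ shows that $\Phi_j(f)\to\Phi_j(\Xi)$ as $\e\to0$. By Corollary \ref{near}(c), $\|f\|\to\|\Xi\|$. This forces most of the mass of $f$ to lie in fibres $f_v$ which are nearly unit point masses. On the directions of $\Xi$, the fibre seen from the point depends only on the type. So, given $\alpha>0$, we can fix $\e$ such that
\begin{equation}\label{close}
\|f-T_t\Xi\|_1\le\alpha
\end{equation}
for a shift $t$ depending only on the type. In particular, the constraint involving $1/2$ is not active.

For an ergodic joining, let $f'$ be the same function of $\Xi'$ as $f$ is of $\Xi$. Call $\|f-f'\|_1$ the \textbf{distance} of the joining. The cost exceeds the distance by at most $2\alpha$. For fixed $f$, the distance tends to zero with the cost. Indeed, $f$ is a measurable function of $\Xi$, the norm $\|f-f'\|^2$ is a sum of variances, and $f$ and $f'$ have the same law.

\begin{Lemma}\label{doubling}
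There are $r_0\le\alpha$ and $C_0$, independent of $\eta$, with the following property. Let $r\le r_0$, and let $\eta$ be small in terms of $r$. Suppose that an ergodic system carries $\Xi$ and $C_0$ further copies, all within distance $2r$ of $\Xi$. Then two of these copies are within distance $r/2$ of each other.
\end{Lemma}
\begin{proof}
Let $F_j=F_{\varphi_j}(f)$, and let $F_j^v$ be the same product with the factor $v$ omitted. The derivative of the first term of $\mathcal J$ in the direction $\Delta$ is
\[\sum_jc'_j\,\E\sum_v(F_j^v-\E F_j)\Delta_v(\varphi_j),\]
with bounded $c'_j$. Average the test functions over $K$, and average $F_j^v$ over $G_v$. The expression becomes $\langle S,\Delta\rangle=\E\int S\varrho\,d\Delta$, for a visible $G\rtimes K$-invariant function $S$ on $Z$. This function has three properties.
\begin{itemize}
\item It vanishes $\lambda$-almost everywhere, by Lemma \ref{T}(a).
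\item For two copies, $|S-S'|\le C\|f-f'\|_1$, by the Lipschitz bound.
\item Over any equivariant set of atoms, the unit neighbourhood along lines of $R=\{S\ge\e/4\}$ has intensity at most $C$. This follows from \eqref{bessel} applied to $S$ and $\partial_sS$.
\end{itemize}

Let $f^*$ be any weight system of intensity at most $\lambda$, without diffuse part, on an extension. Condition it on $\Xi$, average over $K$, and discard the diffuse part, on which $S=0$. A short step from $f$ towards the result stays in $\mathcal W$. Since $\mathcal J$ has bounded second derivatives along such steps,
\begin{equation}\label{opt}
\langle S-\e,f^*-f\rangle-2\e(f,f^*-f)\le C\sqrt\eta,
\end{equation}
where $(\cdot,\cdot)$ is the inner product of $\|\cdot\|$.

Taking $f^*=f1_{S\ge\e/2}$ shows that $f$ has mass $O(\sqrt\eta)$ on $\{S<\e/2\}$. If $r_0$ is small, every copy $f_a$ therefore has mass $O(\sqrt\eta)$ outside $R$. We discard that mass.

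For $\Delta$ supported on $R$ we have $\|\Delta\|_1\le C\|\Delta\|$. To see this, note that between points of $R$ the function $e^{-|s|}*\Delta$ is a combination of $e^{s}$ and $e^{-s}$. So its $L^1$ norm is controlled on the unit neighbourhood of $R$, where Cauchy--Schwarz applies.

Now let $\Delta=f_a-f_b$. Apply \eqref{opt} to each of $f_a,f_b$ with the other as $f^*$, and add. Expanding around $f$ with Lemma \ref{T}(c), we get
\[2\e\|\Delta\|^2\le\langle S_a-S_b,\Delta\rangle+C\sqrt\eta=\mathcal C(\Delta,\Delta)+O(r^3+\sqrt\eta).\]
The form $\mathcal C$ is a finite combination of $K$-averages of
\[\E\sum_{v\ne v'}F_j^{v,v'}\Delta_v(\varphi_j)\Delta_{v'}(\varphi_j).\]
Only a bounded expected number of directions contributes to this sum. By Lemma \ref{T}(c), products of an orthonormal family satisfy Bessel's inequality for the measure on pairs. Hence $\mathcal C$ has bounded Hilbert--Schmidt norm, and its eigenvalues above $\e/2$ span a space of bounded dimension.

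The displayed inequality gives $\|\Delta\|\le Cr$. If $\|\Delta\|_1\ge r/2$, it also shows that the projection of $\Delta$ to that space has norm at least $cr$. A packing argument finishes the proof.
\end{proof}

Consider the ergodic joinings of distance at most $r\le2r_0$. Their cost is at most $4\alpha$. By \eqref{lip}, the signal of $\Xi$ along each direction of $\Xi'$ is within $C\alpha$ of a Palm law. For small $\alpha$, Lemma \ref{T}(a),(d) and Corollary \ref{near}(a) then show that $\E[\Xi'\mid\Xi]$ has no diffuse part.

Let $\cD_r(\Xi)$ be the essential union of the atoms of all these conditional expectations. Place a point on each of its directions as in Corollary \ref{near}(b). By that corollary and exhaustion, $\cD_r$ is a visible, $K$-equivariant process containing $\Xi$. Its additional points have intensity at most $\kappa=\kappa(C\alpha)$. If $\Xi'$ is within distance $r'$ of $\Xi$, then composing joinings gives
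\[\cD_r(\Xi')\subseteq\cD_{r+r'}(\Xi)\]
as sets of directions.

\begin{Lemma}\label{barrier}
If $\eta$ is small, there is $r>0$ such that $\cD_r(\Xi')$ and $\cD_r(\Xi)$ have the same directions in every ergodic joining of distance at most $r$.
\end{Lemma}
\begin{proof}
It suffices to find $r$ with $\cD_{2r}=\cD_r$. Suppose that this fails for some $r$. Then there is a joining $(\Xi_0,\Xi)$ of distance at most $2r$ in which points of $\Xi$, of some type $i$, lie outside $\cD_r(\Xi_0)$.

Take infinitely many random $K$-conjugates $\Xi_1,\Xi_2,\dots$ of $\Xi_0$, independent given $\Xi$. By Palm ergodicity, the conditional probability that a point of type $i$ lies outside $\cD_r(\Xi_1)$ is a positive constant. So every such point lies outside some $\cD_r(\Xi_j)$.

On an ergodic component, Lemma \ref{doubling} gives fewer than $C_0$ indices such that each $\Xi_j$ is within $r/2$ of $\Xi_{j'}$ for one of them. Then $\cD_{r/2}(\Xi_{j'})\subseteq\cD_r(\Xi_j)$. For one index $j'$, therefore, a proportion $1/C_0$ of the points of type $i$ lies outside $\cD_{r/2}(\Xi_{j'})$. All of them lie in $\cD_{2r}(\Xi_{j'})$.

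Thus the intensity of $\cD_{2r}$ exceeds that of $\cD_{r/2}$ by at least $c/C_0$. This can happen for only boundedly many of the values $r=4^{-l}r_0$. Choose $\eta$ small enough for that many values and one more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Fix $\sigma_1\le\sigma_0$ so small that finite displacements are below $t_0$ in every ergodic joining of cost at most $2\sigma_1$. For small $\alpha$, take $f$ and $r$ as above and write $\cD=\cD_r$. Consider an ergodic joining $(\Xi,\Xi')$ of cost at most $\sigma_1/2$, with cost so small that its distance is at most $r/2$. Let $J$ be the joining of two copies of $\Xi'$ which are independent given $\Xi$.

The original joining displaces the points of $\cD$ along their lines, and the mean displacement given $u$ is a nonrandom function. In every ergodic component of $J$ these means cancel. So they also vanish in every component of a composition of conjugates of $J$.

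Suppose that some such composition reaches cost $\sigma_1$. At the first step where it does, the cost is at most $2\sigma_1$. By Lemma \ref{barrier}, the points of infinite displacement have intensity at most $\kappa$. By \eqref{lip} and Corollary \ref{near}(a), the displacements of $\cD$ are bounded. So the mean displacement given $u$ of the other points of $\Xi$ is $O(\kappa)$ in $L^1(U)$.

If this happened for arbitrarily small $\alpha$, a weak limit would contradict Lemma \ref{meanzero}. Fix $\alpha$ for which it does not. By Lemma \ref{terminal}, $J$ is trivial, so $\Xi'$ is visible.

Its displacement is then a function $\psi(u)$. If $\psi=\infty$ on a set of positive measure, then over that set $\cD\setminus\Xi$ has the full intensity of $\Xi$. This is impossible, since that intensity is small and constant on each type. So $\Xi'=T_\psi\Xi$.

It remains to describe the group $\mathcal S$ of functions $\psi$ whose shears preserve $\bP$. It is closed in $L^2(U)$, and its small elements satisfy $\|\psi\|_\infty\le C\|\psi\|_2$. A subspace on which such an inequality holds has bounded dimension. Let $\cV$ be the largest subspace contained in $\mathcal S$.

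Suppose that nonzero $\psi_j\in\mathcal S$, orthogonal to $\cV$, tend to zero. Integer combinations of the $\psi_j$ approximate small real combinations. So the same dimension bound shows that $\psi_j/\|\psi_j\|_2$ has a convergent subsequence. Its limit spans a line in $\mathcal S$ orthogonal to $\cV$, which is absurd. Hence $\mathcal S$ agrees with $\cV$ near zero.
\end{proof}

\section{Concluding the proof of Theorem \ref{main}}\label{sdrift}
The space $\cV$ is finite-dimensional and $K$-invariant. So its elements are polynomial in $\theta$ and locally constant in $m$. After shrinking $K_p$ and splitting types, we may assume that they depend only on $(\theta,i)$.

Let $B$ be the unit ball of a Euclidean norm on $\cV$, and put $\cV_u=\{q:q(u)=0\}$. We say that $z$ \textbf{passes through} $(q,\gamma)\in\cV\times\Gamma$ if $s+q(u)=0$ and $\gamma\in A$. The next lemma is where curvature enters.

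\begin{Lemma}\label{lie}
There is $N_1$ with the following property. Let $\Psi:B\times\Z_p^{n-2}\to\cV$ be bounded and measurable. Suppose that for almost every $u$ the function $\Psi(q,\gamma)(u)$ is
\begin{itemize}
\item invariant under translating $\gamma$ by $m^\perp$,
\item affine along $\cV_u$,
\item constant along every $w\in\cV_u$ with $dw(\theta)=0$.
\end{itemize}
Then $\Psi$ is affine in $q$, depends on $\gamma$ only modulo $p^{N_1}$, and has the form
\[\Psi(q,\gamma)(u)=a(-q(u),\theta)+dq(\theta)\cdot\beta(\theta).\]
Here $a$ is affine in its first variable, and $a,\beta$ are analytic. Apart from the variables shown, they depend only on $i$ and on $\gamma+m^\perp$ modulo $p^{N_1}$.
\end{Lemma}
\begin{proof}
A Fourier coefficient of $\Psi$ in $\gamma$ vanishes at $u$ unless the character is trivial on $m^\perp$. If the character has large order, each type has an open set of $m$ for which it is not. The coefficient does not depend on $m$, so it is zero. This gives $N_1$.

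Mollify in $q$. The Hessian of $\Psi$ at any point, evaluated at $u$, factors through first jets at $\theta$ and vanishes on $\cV_u\times\cV_u$. On each type it therefore has the form
\[(w,w')\mapsto L(ww'),\qquad L=a_0+\beta_0\cdot d,\]
with analytic coefficients. So $L$ maps products of two elements of $\cV$ into $\cV$.

Suppose that $\beta_0\ne0$, and restrict to a nonconstant integral curve of $\beta_0$. The restrictions of $\cV$ form a space of some dimension $d$. We have $d\ge3$, because quadratic forms separate any three projective points. Comparing orders of vanishing shows that the products span at least $2d-1$ dimensions, while $L$ has a kernel of dimension at most one. So $2d-2\le d$, a contradiction.

Hence $\beta_0=0$, and the same count gives $a_0=0$. Thus $\Psi$ is affine in $q$, and the hypotheses give the stated form.
\end{proof}

Let $\mathfrak h$ be the finite-dimensional space of these maps $\Psi$. For large $N$, let $\Gamma_N$ be the $p^N$-torsion of $\Gamma$, identified with $(\Z/p^N)^{n-2}$. We keep only the points whose flat meets $\Gamma_N$. The \textbf{colour} of a point is $(i,A\cap\Gamma_N)$, and its \textbf{class} is the reduction of its colour modulo $p^{N_1}$.

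For $\Psi\in\mathfrak h$ and $V>0$, let $e^{\Psi,V}$ move the points of each class by the time-one flow of the vector field
\[-\bigl(a(s/V,\theta),\ \beta(\theta)/V\bigr)\]
in the variables $(s,\theta)$. For fixed $\gamma$, this moves all hyperplanes with $\gamma\in A$ by one affine map of $\cV$, namely the flow of $q\mapsto\Psi(q/V,\gamma)$.

Let $\omega,\omega'$ be two configurations. The \textbf{partner} of $z\in\omega$ at scale $V$ is the point $z'\in\omega'$ of the same class for which
\[D_z=(s'-s,\ V(\theta'-\theta))\]
is smallest. Let $\Err_V(\omega,\omega')$ be the average over $(q,\gamma)\in VB\times\Gamma_N$ of $\sum\min(1,|D_z|)$. The sum is over the $z\in\omega$ with $\gamma\in A$ and $0\le s+q(u)<1$, and a term is replaced by $1$ if $z'$ has a different colour.

We use the scales $V_j=(1+\kappa_0)^j$ for $j\ge j_0$, with $\kappa_0$ small. A \textbf{correction} at scale $V_j$ is a composition of maps $e^{\Psi_l,V_l}$ with $j_0\le l\le j$ and $|\Psi_l|\le1$. Its affine maps have linear part $I+O(1/V_{j_0})$ and translation part $O(j)$.

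For each $N$ we fix a set $\mathcal E_N$ of \textbf{typical} configurations, of positive probability, on which the following hold uniformly as $V=V_j\to\infty$.
\begin{enumerate}
\item[(i)] The averages over $VB\times\Gamma_N$ of the $F_{\varphi_l}$, of counts, and of counts of nearly parallel pairs converge. For each fixed $l$, the limit for $F_{\varphi_l}$ tends to $\E F_{\varphi_l}$ as $N\to\infty$.
\item[(ii)] The measure $V^{-1}\sum_z\delta_{(s/V,\theta,\mathrm{colour})}$ converges to its mean.
\item[(iii)] Among the points with $|s|\le CV$, every cap of radius $\rho$ contains at most $\max(1,C_NV\rho^{3/2})$ of the $\theta$.
\end{enumerate}
Conditions (i) and (ii) come from the ergodic theorem, Lemma \ref{T} and Egorov's theorem. For (iii), take dyadic $\rho$. If $\rho\ge V^{-1/4}$, Chebyshev's inequality bounds the failure probability by $C/(V\rho^3)$. If $V^{-2/3}\le\rho<V^{-1/4}$, counting pairs bounds it by $C\rho^{n-4}$. Smaller caps contain a pair with probability at most $CV^{-2/3}$. These bounds are summable.

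\begin{Lemma}\label{improve}
There is a small $\e>0$ such that, for any fixed $\kappa_0$, all large $N$ and then all large $j_0$ have the following property. Let $\omega,\omega'\in\mathcal E_N$ and $V=V_j$, and let $h$ be a correction at the preceding scale. If $\Err_V(\omega,h\omega')\le2\e$, then
\[\Err_V(\omega,e^{\Psi,V}h\omega')\le\e\]
for some $\Psi\in\mathfrak h$ with $|\Psi|\le1$.
\end{Lemma}
\begin{proof}
Suppose that for arbitrarily large $N$ there are counterexamples with $j_0\to\infty$.

\emph{Step 1: the limit in $V$.} Fix $N$. Decorate each $z\in\omega$ with $D_z$, allowing the value $\infty$, and with the colour of its partner in $h\omega'$. The decorated measures in (ii) have a subsequential limit $\fm$. For $P=(q,\gamma)\in B\times\Gamma_N$, let $\fm_P$ be its slice on the rescaled hyperplanes through $P$.

For $D=(D_s,D_\theta)$ put $D(q)=D_s+dq(\theta)\cdot D_\theta$. Put $\delta(P)=D(q)$ if $D$ is finite and the flat of the partner contains $\gamma$, and $\delta(P)=\infty$ otherwise. Let $c(P)$ be the $\fm_P$-integral of $\min(1,|D(q)|)$, with integrand $1$ if $D=\infty$ or the colours differ. Then $\int c\,dP\le C\e$.

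Translate the decorated pair $(\omega,h\omega')$ by $(Vq,\gamma)$, with $P$ uniform, and take a weak limit. The result is invariant under $\cV\times\Gamma_N$. Let $\phi$ be a continuous function of a decorated point. The computation in Lemma \ref{T} shows that the first moment of $\sum\phi$, tested against functions of $P$, is that of $\fm_P(\phi)$. It also shows that the pair moment is $\int\fm_P(\phi)^2\,dP$; nearly parallel pairs are negligible by (i). Hence the decorated intensity on each $\cV$-ergodic component is $\fm_P$.

In this limit, a point with the same class and the same $\theta$ as $z$ can only be the partner of $z$. Indeed, the corrections are uniformly bi-Lipschitz on each class, so (iii) applies to $h\omega'$. At most one point of the class is therefore within angle $M/V$ of $z$, for fixed $M$. A hyperplane at angle $\rho$ stays near $z$ on a proportion $O(1/(V\rho))$ of $z$. So angles between $M/V$ and $\rho_0$ contribute at most
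\[C_N\sum_{\rho\text{ dyadic}}\frac{1+V\rho^{3/2}}{V\rho}\le C_N\bigl(M^{-1}+\rho_0^{1/2}\bigr).\]

\emph{Step 2: the limit in $N$.} By (i), both marginals tend to $\bP$ as $N\to\infty$. For the second marginal we use that $h$ acts through affine maps which change $VB$ by a vanishing proportion. So any weak limit is a $G$-invariant joining. Points of equal colour now have equal flats, so each ergodic component has cost at most $Cc(P)$.

Apply Proposition \ref{rigid}. There are $\sigma_2>0$ and functions $\Psi_N(P)\in\cV$, with $|\Psi_N(P)|\le Cc(P)$, such that
\begin{equation}\label{star}
\int_{c(P)\le\sigma_2}\fm_P\bigl(\min(1,|\delta(P)-\Psi_N(P)(u)|)\bigr)\,dP\longrightarrow0.
\end{equation}
Consequently, for every $P$,
\begin{equation}\label{point}
\min(1,|\delta(P)|)\le Cc(P)+o(1).
\end{equation}
Here and below, $o(1)$ denotes a term whose mean tends to zero as $N\to\infty$.

\emph{Step 3: $c$ is small almost everywhere.} Call a hyperplane \emph{grazing} if its section of $B$ has radius below a small constant. The grazing hyperplanes are a small proportion of those through any $P$.

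An affine function on a ball is controlled by its truncated mean. Also, distinct flats of one type share at most half of their points in $\Gamma_N$. So for a non-grazing hyperplane, the integrand of $c$ is at most $C$ times the average of $\min(1,|\delta(P')|)$ over all $P'$ through which it passes. For a grazing one, it is at most twice the average over $\gamma'$ alone. By \eqref{point},
\[c\le\mathcal Tc+o(1)\]
for a positive operator $\mathcal T$.

The grazing part of $\mathcal T$ has small norm on $L^1$ and $L^\infty$. The other part is dominated by convolution with the average over $u$ of Haar measure on bounded parts of $\cV_u\times m^\perp$, followed by an averaging in $\gamma$. This average is absolutely continuous. In the real factor this holds by the coarea formula, since $dw(\theta)\ne0$ for almost every $w\in\cV_u$. In the $p$-adic factor it holds because the nonzero orbits of $\GL_{n-2}(\Z_p)$ are open.

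Thus $\mathcal T$ is the sum of an operator with a bounded kernel and one of norm at most $1/2$, uniformly in $N$. Iterating the inequality gives
\[c\le C\int c\,dP+o(1)\le C\e+o(1).\]
Fix $\e$ so small that $C\e<\sigma_2$, and set $\Psi_N=0$ where $c>2C\e$. Then \eqref{star} holds for all but a vanishing proportion of $P$, and $|\Psi_N|\le C\e\le1$. It follows that the colours agree, and $D$ is bounded, on all but a vanishing proportion of hyperplanes.

\emph{Step 4: identifying $\Psi_N$.} View $\Psi_N$ as a function on $B\times\Z_p^{n-2}$. By \eqref{star}, $\Psi_N(P)(u)$ is within $o(1)$ of the conditional mean of $D(q)$ on the hyperplane through $P$. That mean satisfies the three conditions of Lemma \ref{lie}, and is uniformly Lipschitz along $\cV_u$ away from the boundary of $B$.

After a smooth cutoff in $q$, the Fourier transform of $\Psi_N(\cdot)(u)$ is therefore concentrated on frequencies which are trivial on $m^\perp$ and bounded on $\cV_u$. A large frequency has these properties for only a small proportion of $u$. An element of $\cV$ is controlled by its values at the remaining $u$. So the $\Psi_N$ are precompact in $L^2$.

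A limit $\Psi$ satisfies the hypotheses of Lemma \ref{lie}, so it lies in $\mathfrak h$. Comparing affine functions on each hyperplane, we obtain $D=(a,\beta)+o(1)$. Applying $e^{\Psi,V}$ subtracts $(a,\beta)$ from $D$. For large $N$ and $j_0$ the new error is thus below $\e$, contrary to our assumption.
\end{proof}

\begin{Lemma}\label{far}
Fix $N$, and let $j_0$ be large. For independent $\omega,\omega'$, the probability that both are typical and that some correction $h$ at scale $V_j$ has $\Err_{V_j}(\omega,h\omega')\le\e$ tends to zero as $j\to\infty$.
\end{Lemma}
\begin{proof}
Put $V=V_j$ and $k=n-1$. If such a correction exists, then for some $\gamma$ and some class, of type $i$ say, the following holds. At least $cV$ points of $\omega$ with $\gamma\in A$ and $|s|\le CV$ have $\theta$ within $1/V$ of $\phi(\theta')$, for one of the $O(V)$ points of $\omega'$ with $|s'|\le CV$. Here $\phi$ is the diffeomorphism of $\Theta_i$ induced by $h$.

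Let $d\ge(k+1)(k+2)/2$ be the dimension of $\cV$ restricted to type $i$. The map $\phi$ comes from a bounded part of the group of linear automorphisms of this space which have the form $w\mapsto a\cdot(w\circ\phi)$. The function $a$ is the image of $1$, so it has at most $d$ parameters. The subgroup with $a=1$ preserves the supremum norm. It is thus a compact group acting on a $k$-manifold, and has dimension at most $k(k+1)/2$. So $O(V^{d+k(k+1)/2})$ maps $\phi$ approximate all of them to within $1/V$.

Fix $\omega'$ and one of these maps. The relevant $\theta$ lie in a set of measure $O(V^{1-k})$. By (ii), $cV$ points of $\omega$ contain at least $c'V^{d-2}$ tuples of length $d-2$ with independent evaluations. By the extension of Lemma \ref{T}(c) noted after its proof, the expected number of such tuples in that set is $O(V^{(2-k)(d-2)})$. The probability is therefore $O(V^{-(k-1)(d-2)})$.

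Since $(k-1)(d-2)>d+k(k+1)/2$ for $k\ge4$, a union bound proves the lemma.
\end{proof}

We can now reach the contradiction. By (i), on typical configurations
\[\Err_{V_{j+1}}\le(1+\kappa_0)\Err_{V_j}+C\kappa_0\]
for large $j$. Choose $\kappa_0$ so that an error at most $\e$ at one scale gives an error at most $2\e$ at the next. Then choose $N$ and $j_0$ as in Lemma \ref{improve}.

The space of configurations is separable, and $\Err_{V_{j_0}}(\omega,\omega')$ is small when $\omega'$ is close to $\omega$. So the typical pairs with $\Err_{V_{j_0}}\le\e$ have positive product measure. For each such pair, Lemma \ref{improve} and induction give a correction with error at most $\e$ at every scale $V_j$. This contradicts Lemma \ref{far}.

The hypothesis of Claim \ref{reduce} therefore holds, and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{shell} and Corollary \ref{gaps}}\label{slast}
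\begin{proof}[Proof of Theorem \ref{shell}]
The variable in question counts the $\xi_j$ in $(\tau,\tau+a]$, where $\tau=\varpi t^n/|\det X|$. Suppose first that $1/|\det X|$ is uniform on an interval, and is independent of the unimodular lattice homothetic to $X\Z^n$. Then $\tau$ is uniform on an interval $[bT,b'T]$ with $T=\varpi t^n$, and Theorem \ref{main} gives the result. Every absolutely continuous distribution is a limit in total variation of mixtures of distributions of this kind.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
Apply Theorem \ref{main} to a probability measure equivalent to Haar measure. A diagonal subsequence converges almost surely for all rational $a$, and hence for all $a$ by monotonicity. Since $e^{-a}>0$, almost every $X$ has infinitely many gaps longer than any given $a$.
\end{proof}

\end{document}
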